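# Spectral gaps for random matrices from the classical compact symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V_1,\dots,V_r$, $r\ge2$, be independent $n\times n$ matrices, uniformly distributed on a classical compact group or on a Cartan-embedded classical symmetric space (asymptotically balanced in the chiral cases). We prove that, with high probability, they have a spectral gap independent of $n$ in all nontrivial irreducible representations of dimension at most $\exp(n^{2-\delta})$. Earlier work reached dimension $\exp(n^{1/3-\delta})$. We also show that words of length $O(n^2\sqrt{\log n})$ approximate every group element to any fixed accuracy in operator norm; length of order $n^2$ is necessary. Finally, we extend strong asymptotic freeness to all representations of degree $o(\sqrt{n/\log n})$. The proofs replace Weingarten expansions by two identities for first order differential operators.

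*AMS subject classifications.* Primary 60B20, 60B15; secondary 22E46, 46L54.

*Key words and phrases.* Random matrices, symmetric spaces, spectral gap, strong convergence, unitary designs.

## 1. Introduction.

Dyson's three circular ensembles and their seven relatives model the time evolution of complicated quantum systems. Collins and Stolz [9] showed that in all ten symmetry classes the linear functions $\mathrm{Tr}(AV)$ of such a matrix $V$ are asymptotically Gaussian. Their tool was the Weingarten calculus of [8]. In principle this calculus integrates every polynomial in the entries of $V$ and $\overline V$, that is, every matrix coefficient $\mathrm{Tr}(A\pi(V))$ of a representation $\pi$. Its asymptotic form, however, requires the degree to be small compared with the matrix size $n$. It is then natural to ask in which representations such matrices still behave randomly.

To be concrete, take two independent Haar matrices $V_1,V_2\in\mathrm{SU}_n$ and a nontrivial irreducible representation $\pi$. Can a unit vector be almost fixed by both $\pi(V_1)$ and $\pi(V_2)$? If not, the pair has a *spectral gap* in $\pi$. A finer question is whether polynomials in $\pi(V_1),\pi(V_2)$ have asymptotically the same norm as in the regular representation of the free group. This is *strong asymptotic freeness*. The difficulty is that only about $2n^2$ random parameters are available, while $\dim\pi$ may be enormous. Matrix concentration, as in the Alon–Roichman theorem [1], needs about $\log\dim\pi$ generators instead of two.

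For the defining representation, strong asymptotic freeness is due to Collins and Male [7], building on Haagerup and Thorbjørnsen [14]. Hastings [15] obtained the gap in the adjoint representation, and Hastings and Harrow [16] in tensor powers of degree up to roughly $n^{1/6}$. Bordenave and Collins [3] proved strong asymptotic freeness up to degree $c\log n/\log\log n$. Magee and de la Salle [19] reached degree $n^\alpha$ for $\alpha<1/42$, and Chen, Garza-Vargas and van Handel [6] reached $\alpha<1/3$. The last range is the largest we know of for a bounded number of Haar generators, even for the gap alone. Large *deterministic* matrix coefficients, as in [6, 10], pose a different problem, since here every tensor leg carries the same random matrices.

For fixed $n$, Bourgain and Gamburd [4] proved a gap in all representations for algebraic generators of a dense subgroup. Varjú [23] obtained polylogarithmic bounds for arbitrary generators of a dense subgroup. The constants in these results depend on $n$ and on the generators.

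We prove a gap up to dimension $\exp(n^{2-\delta})$, hence up to degree $n^{2-2\delta}$, in all ten classes. The exponent $2$ is the natural one: a ball of fixed small radius in the group has volume $\exp(-\Theta(n^2))$, and representations of dimension $\exp(O(n^2))$ resolve such balls. At that scale our estimate loses only a logarithm. It therefore yields an almost optimal bound on the length of the words needed to approximate the whole group. This is a compact analogue of Babai's diameter problem for random generators, treated for finite classical groups by Eberhard and Jezernik [11].

The method is as follows. A function of the random operator, viewed as a matrix-valued function of the generators, has small Dirichlet energy. To each generator we attach a first order operator, which we call its *current*. The currents satisfy two exact identities, which make them behave like a flow on the Cayley tree. At small energy they are almost positive, and this gives strong asymptotic freeness. An almost invariant vector, on the other hand, forces a large current, and we show that a large current costs energy proportional to almost $n^2$.

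The identities are an operator form of the Schwinger–Dyson equations used in [15]. One of them is the Gauss law of lattice gauge theory [18].

Section 2 fixes the notation and states the results. Section 3 develops the calculus of currents, and Section 4 contains the proofs.

## 2. Notation and statement of the main results.

Let $G=G_n$ be one of the groups $\mathrm{SU}_n$, $\mathrm{SO}_n$, $\mathrm{Sp}_n$ of $n\times n$ matrices, with $n$ large and even where necessary. These are the classes A, B/D and C. Put $I_{p,q}=I_p\oplus(-I_q)$, and let $J$ be the standard symplectic matrix. The other seven classes are given by the following involutions $\theta$ of $G$.

- For $\mathrm{SU}_n$: $g\mapsto\overline g$ (AI), $g\mapsto J^{-1}\overline gJ$ (AII), and conjugation by $I_{p,q}$ (AIII).
- For $\mathrm{SO}_n$: conjugation by $I_{p,q}$ (BDI) and by $J$ (DIII).
- For $\mathrm{Sp}_n$: conjugation by $I_{n/2,n/2}$ (CI) and by $I_{p,q}\oplus I_{p,q}$ (CII).

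In the chiral classes AIII, BDI and CII we fix sequences $p(n),q(n)$ with $p-q=o(n)$. Unlike [9], we use the special groups, because the determinant characters of $\mathrm U_n$ and $\mathrm O_n$ obstruct a gap.

Fix a class and an integer $r\ge2$. Let $V_1,\dots,V_r$ be independent. In the three group classes they are Haar distributed. In the other classes they are distributed as $g\theta(g)^{-1}$, with $g$ Haar distributed. Positive constants $c,C$ may change from line to line. Unless stated otherwise, they depend only on the data just fixed.

Throughout, $\pi$ is a nontrivial irreducible unitary representation of $G$, and $d_\pi$ is its dimension. Its highest weight is an integer vector $\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$, normalized for $\mathrm{SU}_n$ by $\lambda_{\lceil n/2\rceil}=0$. We call $k_\pi=\sum_i|\lambda_i|$ its *degree* and $b_\pi=\max_i|\lambda_i|$ its *width*. Set
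$$\mathrm{gap}(\pi)=\min_{\|v\|=1}\ \sum_{i=1}^r\|\pi(V_i)v-v\|^2 .$$

**THEOREM 1.** *There are $c,C>0$ with the following property. Let $0<\delta\le1$ and let $n$ be sufficiently large. With probability at least $1-e^{-cn}$, simultaneously for all $\pi$:*

(i) *if $d_\pi\le\exp(n^{2-\delta})$, then $\mathrm{gap}(\pi)\ge c\delta$;*

(ii) *in all cases, $\mathrm{gap}(\pi)\ge c\,d_\pi^{-C/n^2}/\log n$.*

**THEOREM 2.** *For large $n$ the following holds with probability at least $1-e^{-cn}$. For every $0<\varepsilon<1/2$, each element of $G$ lies within operator norm distance $\varepsilon$ of a word in $V_1^{\pm1},\dots,V_r^{\pm1}$ of length at most*
$$\varepsilon^{-C}\,n^2\sqrt{\log n}.$$

For an element $P$ of a group algebra, let $\|P\|_{\rm red}$ be its norm in the regular representation. Let $F_r$ be the free group of rank $r$.

**THEOREM 3.** *Let $P\in\mathbb C[F_r]$ and $\varepsilon>0$. There is $c=c(P,\varepsilon)>0$ such that, for all large $n$ and all $\pi$,*
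$$\mathbb P\big(\|\pi(P(V))\|>\|P\|_{\rm red}+\varepsilon\big)\le 2d_\pi\, e^{-cn/b_\pi}.\tag{1}$$
*If $1\le K_n=o(\sqrt{n/\log n})$, then*
$$\max_{k_\pi\le K_n}\big|\,\|\pi(P(V))\|-\|P\|_{\rm red}\big|\longrightarrow0\quad\text{in probability.}$$

**REMARK 2.1.** (i) Theorem 1(i) covers all degrees up to $n^{2-2\delta}$. Thus two Haar unitaries form a tensor product expander of that order in the sense of [16]. The theorem also covers the spherical harmonics on $S^{n-1}$ of degree up to $\exp(n^{1-2\delta})$. The bound (1) also tends to zero for the exterior powers of degree $o(n)$ of $\mathrm{SU}_n$.

(ii) For small $\varepsilon$, volume comparison [22] shows that length $cn^2\log(1/\varepsilon)$ is necessary in Theorem 2.

(iii) Some condition on $p,q$ is needed. If $(r+1)\min(p,q)<p+q$, the $V_i$ have a common fixed vector.

(iv) We do not obtain a gap that is uniform over all representations of a fixed group, which is the problem of Gamburd, Jakobson and Sarnak [12]. We identify limiting norms only in the range of Theorem 3.

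## 3. A calculus of currents.

Give the Lie algebra $\mathfrak g$ the scalar product $\mathrm{Tr}(Y^*Y')$, and let $(e_a)$ be an orthonormal basis. Weights carry the dual norm, and $\rho$ is the half sum of the positive roots. The Casimir operator of $\pi$ is the scalar
$$\kappa=\kappa_\pi=-\sum_a d\pi(e_a)^2=|\lambda|^2+2\langle\lambda,\rho\rangle .$$
All $o(1)$ terms refer to $n\to\infty$ and are uniform in $\pi$.

**LEMMA 3.1.** (i) *We have $|\lambda|^2\le k_\pi b_\pi$ and $\kappa\ge cnk_\pi$. Moreover, $\sum_{k_\pi=k}d_\pi\le(2n)^k$.*

(ii) *We have $\sum_\pi d_\pi^{-2}\le2^n$. If $\kappa\le Kn^3$ with $K\ge2$, then $\log d_\pi\le Cn^2\log K$.*

(iii) *If $\pi'$ is irreducible with highest weight $\mu$, then $\sum_a d\pi(e_a)\otimes d\pi'(e_a)\ge-|\lambda||\mu|$.*

(iv) *The Casimir operator of the fixed algebra $\mathfrak k$ of $\theta$, acting in $\pi$, is at most $(\frac12+o(1))\kappa+|\lambda|^2$.*

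PROOF. (i) We have $|\lambda|^2\le\sum\lambda_i^2\le k_\pi b_\pi$. Chebyshev's sum inequality gives $\langle\lambda,\rho\rangle\ge cnk_\pi$; for $\mathrm{SU}_n$, apply it separately to the positive and negative coordinates. Every representation of degree $k$ occurs in $(\mathbb C^n\oplus\overline{\mathbb C^n})^{\otimes k}$.

(ii) By Weyl's formula, $d_\pi=\prod_{\alpha>0}(1+\langle\lambda,\alpha\rangle/\langle\rho,\alpha\rangle)$. The simple roots contribute $\prod_i(1+m_i)$, where the $m_i$ are the Dynkin labels. Hence $\sum d_\pi^{-2}\le\zeta(2)^n\le 2^n$.

The factor of a root $\alpha$ of height $h$ is at most $(Cn/h)(1+\langle\lambda,\alpha\rangle/n)$. There are at most $n$ positive roots of each height, so the factors $Cn/h$ multiply to at most $e^{Cn^2}$. For the remaining factors use Jensen's inequality and $\sum_{\alpha>0}\langle\lambda,\alpha\rangle\le\kappa$.

(iii) On a component of highest weight $\nu$, the operator equals $(\kappa_\lambda+\kappa_\mu-\kappa_\nu)/2$. Also, $\kappa_\nu\le\kappa_{\lambda+\mu}=\kappa_\lambda+\kappa_\mu+2\langle\lambda,\mu\rangle$.

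(iv) Regard $\rho$ and its analogue $\rho_{\mathfrak k}$ as matrices in $\mathfrak g$. The ordered eigenvalues of $\rho/i$ are within $O(1)$ of $n$ equally spaced points filling an interval. This interval is $[-n/2,n/2]$ for $\mathrm{SU}_n$, and $[-n/4,n/4]$ for $\mathrm{SO}_n$ and $\mathrm{Sp}_n$.

For $\rho_{\mathfrak k}$ the interval is halved, with errors $o(n)$. Indeed, in AI and AII the algebra $\mathfrak k$ is $\mathfrak{so}_n$ or $\mathfrak{sp}_n$. In the chiral classes its semisimple part consists of two blocks of the type of $\mathfrak g$, each of size $n/2+o(n)$. In DIII and CI it is $\mathfrak u_{n/2}$, acting as $Y\oplus\overline Y$, so that the scalar product is doubled.

Thus the dominant $G$-conjugate $\rho_{\mathfrak k}^+$ differs from $\rho/2$ by $o(n)$ in each coordinate. A highest weight $\nu$ of $\pi|_{\mathfrak k}$ is the restriction of a weight of $\pi$. Therefore
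$$|\nu|^2+2\langle\nu,\rho_{\mathfrak k}\rangle\le|\lambda|^2+2\langle\lambda,\rho^+_{\mathfrak k}\rangle\le|\lambda|^2+\langle\lambda,\rho\rangle+o(nk_\pi).$$
Now apply (i). □

We next put the ten classes into a common form. It consists of a group $\Lambda$, a symmetric set $\mathcal A$ of letters for which the Cayley graph of $\Lambda$ is a tree, and random elements $U=(U_s)_{s\in\mathcal A}$.

- In the group classes, $\Lambda=F_r$, the set $\mathcal A$ consists of the generators and their inverses, and the $U_s$ are the $V_i^{\pm1}$. Put $\hat\pi=\pi$. For $Y\in\mathfrak g$, let $\partial^s_Y$ be the derivative at $t=0$ along $U_s\mapsto e^{tY}U_s$, with $U_{s^{-1}}=U_s^{-1}$.
- In the other classes, $\mathcal A=\{s_0,\dots,s_r\}$ and $\Lambda$ is the free product of the groups $\{1,s_i\}$. Put $U_s=g_s\theta g_s^{-1}\in G\rtimes\{1,\theta\}$, with independent Haar elements $g_s$. Let $\hat\pi$ be the representation of $G\rtimes\{1,\theta\}$ induced from $\pi$. Let $\partial_Y^s$ be the derivative along $U_s\mapsto e^{tY}U_se^{-tY}$.

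In the second case the elements $s_is_0$ freely generate a copy of $F_r$. Conjugating the $U_{s_i}U_{s_0}$ by $g_{s_0}^{-1}$ gives a tuple distributed as $(V_i)$. Our theorems are invariant under simultaneous conjugation, so we may take $V_i=U_{s_i}U_{s_0}$. Also, $\hat\pi|_G=\pi\oplus(\pi\circ\theta)$, and both summands have the same $\kappa$ and $|\lambda|$.

In all cases the skew-Hermitian matrices $T_a=d\hat\pi(e_a)$ satisfy $\sum_aT_a^*T_a=\kappa$. The vector fields $\partial_a^s=\partial^s_{e_a}$ preserve the law of $U$. Write $\nabla=(\partial_a^s)_{s,a}$ and $\Delta=\sum_{s,a}(\partial_a^s)^2$.

Let $\|\cdot\|_2$ be the Hilbert–Schmidt norm. Let $\mathcal H$ be the Hilbert space of functions $\Psi(U)$ with values in the endomorphisms of the space of $\hat\pi$, with $\|\Psi\|^2=\mathbb E\|\Psi(U)\|_2^2$. The group $\Lambda$ acts unitarily on $\mathcal H$ by $\sigma(s)\Psi=\hat\pi(U_s)\Psi$. We call $\Psi$ *equivariant* if $\Psi(gUg^{-1})=\hat\pi(g)\Psi(U)\hat\pi(g)^*$ for all $g\in G$.

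For Lipschitz $\Psi$, define the *energy* and the *currents* by
$$\mathcal E(\Psi)=\sum_{s,a}\|\partial_a^s\Psi\|^2,\qquad \Omega_s\Psi=-\frac1\kappa\sum_aT_a\,\partial_a^s\Psi .$$
Each $\Omega_s$ is a symmetric operator.

Finally, put $\Gamma_s=1$ in the group classes. In the other classes put $\Gamma_s=\frac2\kappa\sum T_a^*T_a$, where the sum runs over an orthonormal basis of the $(-1)$-eigenspace $\mathfrak p_s$ of $\mathrm{Ad}(U_s)$. Then $0\le\Gamma_s\le2$, and Lemma 3.1(iv) gives
$$\Gamma_s\ge1-o(1)-2|\lambda|^2/\kappa.\tag{2}$$

**PROPOSITION 3.2.** *For every letter $s$,*
$$\Omega_s\,\sigma(s)+\sigma(s)\,\Omega_{s^{-1}}=\Gamma_s\,\sigma(s).\tag{3}$$
*For equivariant $\Psi$,*
$$\sum_{s\in\mathcal A}\Omega_s\Psi=\Psi-\frac1\kappa\sum_aT_a\Psi T_a^* .\tag{4}$$

PROOF. Put $u=\hat\pi(U_s)$. At a given point $U$, we may compute $\Omega_s$ in any orthonormal basis.

In the group classes, $\partial_a^su=T_au$ and $\partial^s_{\mathrm{Ad}(U_s)Y}=-\partial_Y^{s^{-1}}$. Using the basis $\mathrm{Ad}(U_s)e_a$, we get
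$$\Omega_s(u\Psi)=u\Psi+\frac1\kappa\sum_auT_a\partial_a^{s^{-1}}\Psi ,$$
which is (3).

In the other classes, choose a basis of eigenvectors of $\mathrm{Ad}(U_s)$. If $e_a$ is fixed, the field $\partial^s_a$ vanishes at $U$. If $e_a\in\mathfrak p_s$, then $T_au=-uT_a$ and $\partial_a^su=2T_au$. Hence $\Omega_s(u\Psi)=\Gamma_su\Psi-u\Omega_s\Psi$.

In both cases $\sum_s\partial_a^s$ generates simultaneous conjugation. Equivariance therefore gives $\sum_s\partial_a^s\Psi=[T_a,\Psi]$. Multiplying on the left by $-T_a/\kappa$ and summing gives (4). □

The next estimate is the source of the small energy. It is linear in $|f'|$, whereas a pointwise bound on the gradient would be quadratic in the logarithmic derivative of $f$.

**PROPOSITION 3.3.** *Let $P\in\mathbb C[\Lambda]$ be self-adjoint and put $X=\hat\pi(P(U))$. Let $\varphi\ge0$ be convex and $C^1$, and suppose that $f=\varphi^2$ is $C^2$. Then, for every real Lipschitz function $w(U)$,*
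$$\mathcal E(w\varphi(X))\le C_P\,\kappa\,\mathbb E\big[w^2\,\mathrm{Tr}|f'(X)|\big]+10\,\mathbb E\big[|\nabla w|^2\,\mathrm{Tr}f(X)\big].$$

PROOF. Write $\varphi[x,y]$ for the divided difference. In an eigenbasis of $X$ with eigenvalues $x_j$, we have $(\partial\varphi(X))_{jk}=\varphi[x_j,x_k](\partial X)_{jk}$; see [2], Section V.3. Put $h=\mathrm{Tr}f(X)$ and
$$Q=\sum_{s,a}\sum_{j,k}f'[x_j,x_k]\,|(\partial_a^sX)_{jk}|^2 .$$
Then $\Delta h=Q+\mathrm{Tr}(f'(X)\Delta X)$.

Convexity gives $f''\ge2\varphi'^2$. By Cauchy–Schwarz, $\varphi[x,y]^2\le f'[x,y]/2$. Thus
$$\sum_{s,a}\|\partial_a^s\varphi(X)\|_2^2\le Q/2,\qquad|\nabla h|^2\le2hQ .$$

By the Leibniz rule, $\Delta X$ is a linear combination of boundedly many sums $\sum_au_1T_au_2T_au_3$ with unitary $u_i$. Each such sum has norm at most $\kappa$, so $\|\Delta X\|\le C_P\kappa$. Integration by parts gives
$$\mathbb E[w^2\Delta h]=-2\,\mathbb E[w\nabla w\cdot\nabla h]\le\tfrac12\mathbb E[w^2Q]+4\,\mathbb E[|\nabla w|^2h].$$
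Consequently,
$$\mathbb E[w^2Q]\le2C_P\kappa\,\mathbb E[w^2\mathrm{Tr}|f'(X)|]+8\,\mathbb E[|\nabla w|^2h].$$
It remains to note that $\mathcal E(w\varphi(X))\le\mathbb E[w^2Q]+2\,\mathbb E[|\nabla w|^2h]$. □

The last tool is Haagerup's argument [13], with positive operators in place of the projections onto words with a given first letter.

**LEMMA 3.4.** *Let $\sigma$ be any unitary representation of $\Lambda$. Suppose that there are operators $E_s\ge0$ with*
$$\sum_{s\in\mathcal A}E_s\le1,\qquad E_s+\sigma(s)E_{s^{-1}}\sigma(s)^*\ge1\quad(s\in\mathcal A).$$
*Then $\|\sigma(P)\|\le\|P\|_{\rm red}$ for all $P\in\mathbb C[\Lambda]$.*

PROOF. For a reduced word $x=x's$, put $E_x=\sigma(x')E_s\sigma(x')^*$. For the empty word, put $E_1=1$. The hypotheses give
$$\sum_{t\ne s^{-1}}E_{xt}\le\sigma(x)(1-E_{s^{-1}})\sigma(x)^*\le E_x .$$
Hence $\sum_{|x|=j}E_x\le1$ for every $j$.

Let $x$ have length $\ell$ and prefixes $x_0,\dots,x_\ell$, and put $y_j=x^{-1}x_j$. Define $Q_j=E_{x_j}-E_{x_{j+1}}$ for $j<\ell$, and $Q_\ell=E_x$. These operators are positive, sum to $1$, and satisfy $Q_j\le E_{x_j}$. They also satisfy $\sigma(x)^*Q_j\sigma(x)\le E_{y_j}$. This is trivial for $j=\ell$. For $j<\ell$ it follows from $Q_j\le1-E_{x_{j+1}}$ and the second hypothesis.

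For unit vectors $\xi,\zeta$, Cauchy–Schwarz now gives
$$|\langle\xi,\sigma(x)\zeta\rangle|\le\sum_{j=0}^\ell\langle\xi,E_{x_j}\xi\rangle^{1/2}\langle\zeta,E_{y_j}\zeta\rangle^{1/2}.$$
For each $j$, the pair $(x_j,y_j)$ determines $x$. Therefore $\sum_{|x|=\ell}|\langle\xi,\sigma(x)\zeta\rangle|^2\le(\ell+1)^2$.

It follows that $\|\sigma(P')\|\le(\ell+1)^{3/2}\|P'\|_{\ell^2(\Lambda)}$ whenever $P'$ is supported on words of length at most $\ell$. Apply this to $P'=(P^*P)^m$, whose $\ell^2$ norm is at most $\|P\|_{\rm red}^{2m}$. Take $2m$th roots and let $m\to\infty$. □

## 4. The proofs.

We begin with Theorem 3, because its bounded degree case is needed for Theorem 1.

### 4.1. *Strong asymptotic freeness.*

Let $P\in\mathbb C[\Lambda]$ be self-adjoint, and put $X=\hat\pi(P(U))$. Write $\mathrm{tr}$ for the normalized trace. Consider any sequence of triples $(n,\pi,\beta)$ with $n\to\infty$, $\beta\ge1$ and $\beta b_\pi/n\to0$. We claim that
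$$\limsup\frac1\beta\log\mathbb E\,\mathrm{tr}\,e^{\beta X}\le\|P\|_{\rm red}.\tag{5}$$

Let $\Psi$ be $e^{\beta X/2}$, normalized to be a unit vector of $\mathcal H$. It is equivariant. The function $t\mapsto\log\mathbb E\,\mathrm{tr}\,e^{tX}$ is convex and vanishes at $0$, so
$$\frac1\beta\log\mathbb E\,\mathrm{tr}\,e^{\beta X}\le\langle\Psi,\sigma(P)\Psi\rangle .\tag{6}$$
Proposition 3.3 with $w=1$ gives $\mathcal E(\Psi)\le C_P\beta\kappa$.

For each letter $s$, the fields $-\partial^s_Y$ generate a unitary action of $G$ on scalar functions of $U$. These actions commute for different $s$. Say that a function has *bandwidth* at most $B$ if, for each of these actions, it involves only highest weights $\mu$ with $|\mu|\le B$. Let $\mathcal H(B)$ consist of the equivariant elements of $\mathcal H$ whose entries have bandwidth at most $B$.

The currents preserve $\mathcal H(B)$. The entries of $\hat\pi(U_s)$ have bandwidth at most $2|\lambda|$, so $\sigma(s)\mathcal H(B)\subset\mathcal H(B+2|\lambda|)$. Apply Lemma 3.1(iii) to $\Omega_s$, and also to the last term in (4), where the second representation is the dual of $\hat\pi$. We obtain
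$$\Omega_s\ge-\frac{|\lambda|B}\kappa,\qquad\sum_s\Omega_s\le1+\frac{|\lambda|^2}\kappa\qquad\text{on }\mathcal H(B).\tag{7}$$

Put $\eta=(\beta|\lambda|^2/\kappa)^{1/4}$ and $B=\eta\kappa/|\lambda|$. By Lemma 3.1(i), $\eta\to0$. Moreover,
$$|\lambda|B/\kappa=\eta,\qquad|\lambda|^2/\kappa\le\eta^4,\qquad|\lambda|/B\le\eta^3 .$$
Let $\Psi'$ be the projection of $\Psi$ onto bandwidth at most $B$. It is still equivariant. Since $\kappa_\mu\ge|\mu|^2$,
$$\|\Psi-\Psi'\|^2\le\mathcal E(\Psi)/B^2\le C_P\eta^2\to0 .$$

Take the Hilbert space ultraproduct of the spaces $\mathcal H$ along a free ultrafilter. Let $\mathcal K$ be the closure of the subspace represented by bounded sequences lying in $\mathcal H(jB)$ for some fixed $j$. The operators $\sigma(s)$ induce a unitary representation of $\Lambda$ on $\mathcal K$. By (7), the currents induce bounded operators $E_s\ge0$ with $\sum_sE_s\le1$. By (2) and (3), $E_s+\sigma(s)E_{s^{-1}}\sigma(s)^*\ge1$.

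The sequence $\Psi$ defines a unit vector of $\mathcal K$. By Lemma 3.4, the ultralimit of the right side of (6) is at most $\|P\|_{\rm red}$. The ultrafilter was arbitrary, so (5) follows.

Let $0<\varepsilon\le1$. Since the sequence in (5) was arbitrary, there is $c_0>0$ such that
$$\mathbb E\,\mathrm{tr}\,e^{\beta X}\le e^{\beta(\|P\|_{\rm red}+\varepsilon/2)}$$
for all large $n$, all $\pi$ and all $1\le\beta\le c_0n/b_\pi$. Markov's inequality gives
$$\mathbb P\big(\max\operatorname{spec}X>\|P\|_{\rm red}+\varepsilon\big)\le2d_\pi\,e^{-c_0\varepsilon n/(2b_\pi)}.\tag{8}$$
If $c_0n/b_\pi<1$, this is trivially true. Applying (8) to $P^*P$ proves (1).

By Lemma 3.1(i), the sum of the bounds (1) over $k_\pi\le K_n$ is at most $4(2n)^{K_n}e^{-cn/K_n}$. This tends to zero, which proves the uniform upper bound.

The lower bound follows by a standard argument. If it failed, a diagonal choice would give deterministic tuples $V$ and representations $\pi$, along a subsequence, such that $\limsup\|\pi(P'(V))\|\le\|P'\|_{\rm red}$ for all $P'$, with strict inequality for $P'=P$. These define a unital $*$-homomorphism from $C^*_{\rm red}(F_r)$ to $\prod M_{d_\pi}/\bigoplus M_{d_\pi}$ which is not isometric. That is impossible, because $C^*_{\rm red}(F_r)$ is simple [20]. Theorem 3 is proved. □

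### 4.2. *An uncertainty principle.*

Put $D_s=1-\hat\pi(U_s)$ and
$$H=\sum_{s\in\mathcal A}D_s=\frac12\sum_{s\in\mathcal A}D_s^*D_s .$$
Then
$$\mathrm{gap}(\pi)\ge\min\operatorname{spec}H.\tag{9}$$
In the group classes this is an equality. In the other classes, let $v$ be a unit vector in $\pi$. Then $\xi=(v+\hat\pi(U_{s_0})v)/\sqrt2$ is a unit vector with $\langle\xi,H\xi\rangle=\frac12\sum_i\|\pi(V_i)v-v\|^2$, which gives (9).

Let $\tau$ be the restriction of $\mathrm{Ad}\otimes\mathrm{Ad}$ to the orthogonal complement of $\sum_ae_a\otimes e_a$. Since $\mathfrak g_{\mathbb C}$ is simple, all irreducible components of $\tau|_G$ are nontrivial. They have width at most $4$ and total dimension at most $n^4$, and $\tau$ embeds in the direct sum of the corresponding representations $\hat\pi$.

Let $\gamma(U)$ be the least eigenvalue of $\sum_s(1-\tau(U_s))$. The adjacency operator of the Cayley tree has norm $2\sqrt{|\mathcal A|-1}$ [17]. Put $3\gamma_0=|\mathcal A|-2\sqrt{|\mathcal A|-1}$, which is positive because $|\mathcal A|\ge3$. Define
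$$\chi(U)=\min\{1,(\gamma(U)/\gamma_0-1)_+\}.$$
This cutoff is invariant under conjugation. Since $\|d\tau(Y)\|\le4\|Y\|_2$, it satisfies $|\nabla\chi|\le C$. By (8),
$$\mathbb P(\chi\neq1)\le e^{-cn}.\tag{10}$$

**LEMMA 4.1.** *Fix $U$ with $\chi(U)>0$. Let $0<t\le1$, and let $\Pi$ be the spectral projection of $H$ for $[0,t]$.*

(i) *For all matrices $Y_a$,*
$$\Big\|\sum_aT_a\Pi Y_a\Big\|_2^2\le C\kappa\,n^{-2+Ct}\sum_a\|Y_a\|_2^2 .$$

(ii) *If $Z=\Pi Z$ and $\|Z\|_2=1$, then $\sum_s\mathrm{Tr}(Z^*\Gamma_sZ)\ge3-o(1)-Ct^{1/4}$.*

PROOF. (i) Put $N=\dim\mathfrak g$, which is of order $n^2$. The operator $A=1-H/(2|\mathcal A|)$ is the average of $\hat\pi$ over one step of the lazy random walk on the letters. Let $x$ be the product of the $U_s$ along $R$ steps of this walk, and let $O=\mathrm{Ad}(x)$. Since $\gamma(U)\ge\gamma_0$, we can choose $R\le C\log n$ such that
$$\big|\mathbb E_x[O_{ab}O_{a'b'}]-\delta_{aa'}\delta_{bb'}/N\big|\le N^{-3}$$
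for all indices.

Now $T_a\hat\pi(x)=\hat\pi(x)\sum_bO_{ab}T_b$. For any matrices $Z_a$, Jensen's inequality therefore gives
$$\begin{aligned}\Big\|\sum_aT_aA^RZ_a\Big\|_2^2&\le\mathbb E_x\Big\|\sum_{a,b}O_{ab}T_bZ_a\Big\|_2^2\\&\le\frac1N\sum_{a,b}\|T_bZ_a\|_2^2+\frac1{N^3}\Big(\sum_{a,b}\|T_bZ_a\|_2\Big)^2\le\frac{2\kappa}N\sum_a\|Z_a\|_2^2 .\end{aligned}$$
On the range of $\Pi$, the operator $A^R$ has an inverse of norm at most $n^{Ct}$. Take $Z_a=A^{-R}\Pi Y_a$.

(ii) In the group classes the sum equals $2r\ge4$. In the other classes, define a positive semidefinite matrix of trace $1$ on $\mathfrak g$ by
$$\Sigma_{ab}=\kappa^{-1}\,\mathrm{Re}\,\mathrm{Tr}\big((T_aZ)^*T_bZ\big).$$
It is the Gram matrix of the real linear map $Y\mapsto\kappa^{-1/2}d\hat\pi(Y)Z$, whose Hilbert–Schmidt norm is $\|Z\|_2$. Replacing $Z$ by $\hat\pi(U_s)Z$ conjugates $\Sigma$ by $\mathrm{Ad}(U_s)$. Since $\|D_sZ\|_2\le\sqrt{2t}$, this changes $\Sigma$ by at most $2\sqrt{2t}$ in trace norm.

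The Powers–Størmer inequality [21] states that $\|\Sigma^{1/2}-\Sigma'^{1/2}\|_2^2\le\|\Sigma-\Sigma'\|_1$. Together with $\gamma(U)\ge\gamma_0$, it shows that $\Sigma^{1/2}$ is within $Ct^{1/4}$ of a scalar matrix in Hilbert–Schmidt norm. Hence $\|\Sigma-I/N\|_1\le Ct^{1/4}$, and
$$\mathrm{Tr}(Z^*\Gamma_sZ)\ge2\dim\mathfrak p_s/N-Ct^{1/4}=1-o(1)-Ct^{1/4}.$$
There are $r+1\ge3$ letters. □

We can now show that almost invariant vectors require large energy.

**PROPOSITION 4.2.** *There are $\varepsilon_0,c,C>0$ such that the following holds for all large $n$, all $\pi$ and all $0<\varepsilon\le\varepsilon_0$. Let $\varphi\ge0$ be a $C^1$ function vanishing on $[\varepsilon,\infty)$, let $l\ge2$, and put $\Psi=\chi^l\varphi(H)$. Then*
$$\mathcal E(\Psi)\ge c\,\frac\kappa\varepsilon\,n^{2-C\varepsilon}\,\|\Psi\|^2 .$$

PROOF. We may assume that $\|\Psi\|=1$. Put $\omega=\max_s\|\Omega_s\Psi\|$. We first bound $\omega$ from below.

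The function $\Psi$ is equivariant and its values are positive semidefinite. Thus $\mathrm{Tr}(\Psi T_a\Psi T_a^*)\ge0$, and (4) gives $\sum_s\langle\Psi,\Omega_s\Psi\rangle\le1$. On the other hand, (3) gives
$$\langle\Omega_s\Psi,\sigma(s)\Psi\rangle+\langle\sigma(s^{-1})\Psi,\Omega_{s^{-1}}\Psi\rangle=\langle\Gamma_s\Psi,\sigma(s)\Psi\rangle .$$
We have $\|\sigma(s)\Psi-\Psi\|\le\sqrt{2\varepsilon}$ for every letter. Replace the translates of $\Psi$ by $\Psi$ and sum over $s$. This yields
$$\sum_s\langle\Psi,\Gamma_s\Psi\rangle\le2+C\sqrt\varepsilon\,(1+\omega).$$
By Lemma 4.1(ii), the left side is at least $5/2$ if $\varepsilon_0$ is small and $n$ is large. Decreasing $\varepsilon_0$ if necessary, we conclude that
$$\omega^2\ge c_1/\varepsilon .\tag{11}$$

For the upper bound, let $L\ge2$ be a constant to be chosen, and assume $L\varepsilon\le1$. Let $\Pi$ be the spectral projection of $H$ for $[0,L\varepsilon]$, and put $\Pi'=1-\Pi$. Split $\partial_a^s\Psi=\Pi\partial_a^s\Psi+\Pi'\partial_a^s\Psi$. These derivatives vanish where $\chi=0$. We use Lemma 4.1(i) for the first part and $\sum_aT_aT_a^*=\kappa$ for the second. Then
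$$\|\Omega_s\Psi\|^2\le\frac C\kappa\,n^{-2+CL\varepsilon}\,\mathcal E(\Psi)+\frac2\kappa\sum_a\|\Pi'\partial_a^s\Psi\|^2 .\tag{12}$$

Since $\Pi'\varphi(H)=0$, the derivative of $\chi$ does not contribute to the last sum. If $h,h'$ are eigenvalues of $H$ with $h>L\varepsilon$, then $|\varphi[h,h']|\le2\varphi(h')/h$. Hence
$$\|\Pi'\partial_a^s\Psi\|\le2\,\|H^{-1}\Pi'(\partial_a^sH)\Psi\| .$$
Insert $\partial H=\frac12\sum_{t\in\mathcal A}\big(D_t^*\,\partial D_t+(\partial D_t^*)D_t\big)$, and use
$$\|H^{-1}\Pi'D_t^*\|^2\le\frac2{L\varepsilon},\qquad\|H^{-1}\Pi'\|\le\frac1{L\varepsilon},\qquad\|D_t\Psi\|^2\le2\varepsilon .$$
For every matrix $Z$ we also have $\sum_a\|(\partial_a^sD_t)Z\|_2^2\le4\kappa\|Z\|_2^2$, and the same holds for $D_t^*=D_{t^{-1}}$. It follows that the last term in (12) is at most $C/(L\varepsilon)$, with $C$ independent of $L$.

Fix $L$ so that this is at most $c_1/(2\varepsilon)$, and take $\varepsilon_0\le1/L$. Comparing (11) with (12) proves the proposition. □

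### 4.3. *The spectral gap.*

We now play Propositions 3.3 and 4.2 against each other. Let $C_1$ be the constant in the exponent in Proposition 4.2. Fix $\varepsilon\le\min(\varepsilon_0,1/C_1)$. Let $M$ be the largest even integer not exceeding $\min(\kappa,c_2n^{2-C_1\varepsilon})$, where $c_2$ is a small constant chosen below. By Lemma 3.1(i), $M\ge cn$.

For $j\ge0$, put $\varepsilon(j)=2^{-j}\varepsilon$ and
$$\nu_j=\mathbb E\big[\chi^{jM}\,\mathrm{Tr}\,1_{[0,\varepsilon(j)]}(H)\big].$$
Thus $\nu_0\le2d_\pi$. For fixed $j$ and even $m$ with $2\le m\le M$, put
$$Z_m=\mathbb E\big[\chi^{jM+m}\,\mathrm{Tr}\,(1-H/\varepsilon(j))_+^m\big].$$

For $m\ge4$, consider
$$\Psi=\chi^{(jM+m)/2}\,(1-H/\varepsilon(j))_+^{m/2},$$
so that $\|\Psi\|^2=Z_m$. Proposition 3.3 gives
$$\mathcal E(\Psi)\le C\Big(\frac{\kappa m}{\varepsilon(j)}+(j+1)^2M^2\Big)Z_{m-2}\le C\,\frac{\kappa M}{\varepsilon(j)}\,Z_{m-2}.$$
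The second inequality uses $M\le\kappa$ and $(j+1)^2\le C2^j$. Proposition 4.2 therefore yields
$$Z_m\le CMn^{-2+C_1\varepsilon}Z_{m-2}\le Z_{m-2}/16 ,$$
provided that $c_2$ is small enough.

Since $Z_2\le\nu_j$ and $Z_M\ge2^{-M}\nu_{j+1}$, we obtain $\nu_{j+1}\le16\cdot2^{-M}\nu_j\le e^{-M/2}\nu_j$. Together with (9), this shows that for every $j\ge1$,
$$\mathbb P\big(\chi=1,\ \mathrm{gap}(\pi)\le2^{-j}\varepsilon\big)\le2d_\pi e^{-c\kappa_\pi}+2d_\pi\exp(-cj\,n^{2-C_1\varepsilon}).\tag{13}$$

It remains to sum over representations. By Lemma 3.1(i), the first terms in (13) sum to at most $2\sum_{k\ge1}(2n)^ke^{-cnk}\le e^{-c'n}$.

For assertion (i), take $j=1$ and $\varepsilon=\delta\min(\varepsilon_0,1/(2C_1))$. By Lemma 3.1(ii), the second terms, summed over $d_\pi\le\exp(n^{2-\delta})$, give at most
$$2^{n+1}\exp\big(3n^{2-\delta}-cn^{2-\delta/2}\big)\le e^{-n}$$
for large $n$.

For assertion (ii), take $\varepsilon=1/\log n$, so that $n^{2-C_1\varepsilon}=e^{-C_1}n^2$. Take $j=1+\lceil C_2n^{-2}\log d_\pi\rceil$, with $C_2$ a large constant. The second term in (13) is then at most $2d_\pi^{-2}e^{-cn^2}$, and Lemma 3.1(ii) applies again. Finally, $2^{-j}\varepsilon\ge d_\pi^{-C_2/n^2}/(4\log n)$.

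Together with (10), this proves Theorem 1. □

### 4.4. *Word length.*

We deduce Theorem 2 deterministically from Theorem 1(ii). The use of exponential weights follows Brooks [5]. Integrals in this subsection refer to normalized Haar measure, and $\nabla$ is the Riemannian gradient on $G$.

Let $0<\delta<1/2$ and $B_\delta=\{g\in G:\|g-1\|\le\delta\}$. The operator norm unit ball of $\mathbb C^{n\times n}$ is covered by $(C/\delta)^{2n^2}$ sets of diameter $\delta$. Hence $\mathrm{vol}(B_\delta)\ge\delta^{Cn^2}$.

We first construct a probability density $\phi$ supported in $B_\delta$ with
$$\int|\nabla\sqrt\phi|^2\le Cn^3/\delta^2 .\tag{14}$$
On $\mathfrak g$, take the density proportional to
$$\exp(-Kn\|Y\|_2^2/\delta^2)\,\min\{1,(2-2\|Y\|/\delta)_+\}^2 .$$
If $K$ is a large constant, the Gaussian factor gives mass at least $1/2$ to $\{\|Y\|\le\delta/2\}$. On the support we have $\|Y\|_2^2\le n\delta^2$. This density therefore satisfies the flat analogue of (14).

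Let $\phi$ be its push-forward under the exponential map. On the support this map is injective, and its differential has singular values in $[1/2,1]$. Its Jacobian is the $\mathrm{Ad}$-invariant function given on the Cartan algebra by $\prod_{\alpha>0}\big(\sin(\alpha/2)/(\alpha/2)\big)^2$. Each coordinate occurs in $O(n)$ roots, so the logarithm of the Jacobian has gradient $O(n^{3/2})$. This proves (14).

Let $D(g)\in\{0,1,\dots,\infty\}$ be the least length of a word $x$ in the $V_i^{\pm1}$ with $g\in xB_\delta$. For $0<a\le1$, define $F\ge0$ by
$$F(g)^2=\int e^{-2aD(h)}\,\phi(h^{-1}g)\,dh .$$
Then $\|F\|^2\ge\mathrm{vol}(B_\delta)$. By Cauchy–Schwarz and (14), $\int|\nabla F|^2\le Cn^3\delta^{-2}\|F\|^2$. Left multiplication by $V_i$ changes $D$ by at most $1$, and so changes $F$ by a factor between $e^{-a}$ and $e^a$. Hence
$$\sum_i\|F(V_i^{-1}\,\cdot)-F\|^2\le Ca^2\|F\|^2 .\tag{15}$$

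Decompose $F$ by the Peter–Weyl theorem. For a large constant $C'$, the representations with $\kappa_\pi>C'n^3/\delta^2$ carry at most a tenth of $\|F\|^2$. By Lemma 3.1(ii), the other nontrivial representations have $\log d_\pi\le Cn^2\log(1/\delta)$. Theorem 1(ii) gives them a gap of at least $\delta^C/\log n$.

Take $a=\delta^{C''}/\sqrt{\log n}$, with $C''$ large. By (15), these representations also carry at most a tenth of $\|F\|^2$. Thus $\int F\ge\sqrt{0.8}\,\|F\|$.

Let $S$ be the union of the sets $xB_{2\delta}$ over words $x$ of length at most $\ell$. Outside $S$ we have $F\le e^{-a\ell}$. For $\ell=\lceil Cn^2\log(1/\delta)/a\rceil$, this is at most $\|F\|/10$. Therefore $\sqrt{0.8}\le\mathrm{vol}(S)^{1/2}+1/10$, and so $\mathrm{vol}(S)>1/2$.

For every $g\in G$, the sets $S$ and $gS^{-1}$ then intersect, which means that $g\in SS$. Thus $g$ lies within $4\delta$ of a word of length at most $2\ell$. Taking $\delta=\varepsilon/4$ proves Theorem 2. □

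## References

[1] Alon, N. and Roichman, Y. (1994). Random Cayley graphs and expanders. *Random Structures Algorithms* **5** 271–284.

[2] Bhatia, R. (1997). *Matrix Analysis*. Springer, New York.

[3] Bordenave, C. and Collins, B. (2024). Strong asymptotic freeness for independent uniform variables on compact groups associated to nontrivial representations. *Invent. Math.* **237** 221–273.

[4] Bourgain, J. and Gamburd, A. (2012). A spectral gap theorem in SU(d). *J. Eur. Math. Soc.* **14** 1455–1511.

[5] Brooks, R. (1981). A relation between growth and the spectrum of the Laplacian. *Math. Z.* **178** 501–508.

[6] Chen, C.-F., Garza-Vargas, J. and van Handel, R. A new approach to strong convergence II. The classical ensembles. arXiv:2412.00593.

[7] Collins, B. and Male, C. (2014). The strong asymptotic freeness of Haar and deterministic matrices. *Ann. Sci. Éc. Norm. Supér.* **47** 147–163.

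[8] Collins, B. and Śniady, P. (2006). Integration with respect to the Haar measure on unitary, orthogonal and symplectic group. *Comm. Math. Phys.* **264** 773–795.

[9] Collins, B. and Stolz, M. (2008). Borel theorems for random matrices from the classical compact symmetric spaces. *Ann. Probab.* **36** 876–895.

[10] Collins, B. and Yamagishi, Y. A Sudakov–Fernique proof of Lehner-type edge bounds for matrix-valued GUE sums. arXiv:2606.21137.

[11] Eberhard, S. and Jezernik, U. (2022). Babai's conjecture for high-rank classical groups with random generators. *Invent. Math.* **227** 149–210.

[12] Gamburd, A., Jakobson, D. and Sarnak, P. (1999). Spectra of elements in the group ring of SU(2). *J. Eur. Math. Soc.* **1** 51–85.

[13] Haagerup, U. (1979). An example of a non nuclear C\*-algebra, which has the metric approximation property. *Invent. Math.* **50** 279–293.

[14] Haagerup, U. and Thorbjørnsen, S. (2005). A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. *Ann. of Math.* **162** 711–775.

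[15] Hastings, M. B. (2007). Random unitaries give quantum expanders. *Phys. Rev. A* **76** 032315.

[16] Hastings, M. B. and Harrow, A. W. (2009). Classical and quantum tensor product expanders. *Quantum Inf. Comput.* **9** 336–360.

[17] Kesten, H. (1959). Symmetric random walks on groups. *Trans. Amer. Math. Soc.* **92** 336–354.

[18] Kogut, J. and Susskind, L. (1975). Hamiltonian formulation of Wilson's lattice gauge theories. *Phys. Rev. D* **11** 395–408.

[19] Magee, M. and de la Salle, M. Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations. arXiv:2409.03626.

[20] Powers, R. T. (1975). Simplicity of the C\*-algebra associated with the free group on two generators. *Duke Math. J.* **42** 151–156.

[21] Powers, R. T. and Størmer, E. (1970). Free states of the canonical anticommutation relations. *Comm. Math. Phys.* **16** 1–33.

[22] Szarek, S. J. (1998). Metric entropy of homogeneous spaces. *Banach Center Publ.* **43** 395–410.

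[23] Varjú, P. P. (2013). Random walks in compact groups. *Doc. Math.* **18** 1137–1175.
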